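# Efficiency and bias of plug-in estimators based on the multivariate log-concave maximum likelihood estimator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study smooth functionals of the log-concave maximum likelihood estimator in $\mathbb R^d$, assuming that the curvature of the true log-density is bounded away from zero and infinity. For $d\le3$ we show that the plug-in estimators are root-$n$ consistent, asymptotically normal and efficient, uniformly over Hölder classes of any order greater than $d/2$. The restriction on the dimension is sharp: for $d\ge4$, neither the covariance matrix nor the entropy of the fitted density is root-$n$ consistent. For every $d\ne4$ we further obtain the exact limits of the plug-in bias and of the log-likelihood ratio, and for $d\le3$ that of the Kullback–Leibler loss. These limits are explicit apart from one constant that depends only on $d$.

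## 1. Introduction

Log-concave densities form a nonparametric class that contains the normal distributions and is closed under marginalization, conditioning and convolution. Their maximum likelihood estimator (MLE) was developed by Dümbgen and Rufibach (2009) in one dimension and by Cule, Samworth and Stewart (2010) in general. It needs no bandwidth or knots, which makes it an attractive alternative to kernel and spline estimators; see Samworth (2018) for a review.

The accuracy of the fitted density has been studied in depth. Its squared Hellinger error is of order $n^{-4/5}$ when $d=1$ [Doss and Wellner (2016)]. Up to logarithms, the worst-case order is $n^{-2/(d+1)}$ when $d\ge2$ [Kim and Samworth (2016), Kur, Dagan and Rakhlin (2019)]. For $d=3$ this improves to $n^{-4/7}$, again up to logarithms, at sufficiently regular densities [Feng et al. (2021)].

Much less is known about functionals. Cule, Samworth and Stewart (2010) proposed estimating moments, entropy and similar quantities by those of the fitted density. The fitted mean equals the sample mean, but the fitted covariance matrix is smaller than the sample covariance matrix [Dümbgen, Samworth and Schuhmacher (2011)]. Chen and Samworth (2013) used the difference both to smooth the MLE and to test log-concavity. The basic question is whether the MLE has the plug-in property of Bickel and Ritov (2003), that is, whether it also estimates smooth functionals efficiently. For $d=1$, Dümbgen and Rufibach (2009) showed under curvature conditions that the fitted and empirical distribution functions are asymptotically equivalent on compact intervals. Their proof uses the ordering of the knots. For $d\ge2$ the question has, to our knowledge, remained open, and the Hellinger bounds give nothing better than $n^{-1/3}$.

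In this paper we answer it in every dimension, for densities with bounded and positive log-curvature. Our first step resembles the argument by which Wang, Liu, Liang and Carroll (2011) proved root-$n$ normality in generalized additive partial linear models. They move the fitted function along a smooth approximant of the direction relevant to the parameter, differentiate the criterion, and show that what is left over is of second order. Under a concavity constraint such a move is generally not admissible. It becomes admissible once a multiple of the true log-density is added to the direction. The true density is used as an interior point in a similar way by Nickl (2007) for Sobolev classes and by Söhl (2015) for the Grenander estimator, and our proof of Theorem 2 follows their pattern.

The resulting score equation holds only up to an error, and our main work is to determine that error. It is negligible for $d\le3$ and dominant for $d\ge4$. We localize the likelihood to small cells and identify its limit by superadditivity, a method used for optimal matching by Dobrić and Yukich (1995). The bias is then recovered by differentiating the limit with respect to the curvature, as one does with a free energy in statistical mechanics. The critical case $d=4$ resembles planar matching [Ajtai, Komlós and Tusnády (1984)], and we treat it through a potential, in the spirit of Ambrosio, Stra and Trevisan (2019).

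Section 2 sets out the model. Section 3 derives the approximate score equation and establishes efficiency for $d\le3$. Section 4 gives the exact bias and the failure of root-$n$ consistency for $d\ge4$, and Section 5 specializes the results to normal data. The main proofs are in the Appendix.

## 2. The model

Let $X_1,\dots,X_n$ be independent observations from a distribution $P$ on $\mathbb R^d$ with density $f_0=e^{\phi_0}$, where $\phi_0$ is concave and $d$ is fixed. Write $\mathbb P_n$ for the empirical measure and $\mu g=\int g\,d\mu$ for a measure $\mu$. The parameters of interest are linear functionals $Pg$, the covariance matrix $\Sigma$ of $P$, and the entropy $-P\phi_0$.

Our first goal is to determine when the corresponding quantities of the fitted density are efficient estimators. The second is to describe their behavior when they are not.

## 3. Estimation method

### 3.1. Maximum likelihood

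For $n\ge d+1$, the MLE $\hat f=e^{\hat\phi}$ almost surely exists and is unique. The function $\hat\phi$ maximizes $\mathbb P_n\phi-\int e^\phi$ over upper semicontinuous concave functions. It is bounded on the convex hull of the data and equals $-\infty$ outside it [Cule, Samworth and Stewart (2010)]. Let $\hat P$ be the distribution with density $\hat f$, and define
$$
T_n(g)=\mathbb P_ng-\hat Pg,\qquad L_n=\mathbb P_n(\hat\phi-\phi_0),\qquad K_n=\hat P(\hat\phi-\phi_0).
$$
Thus $T_n(g)$ is the score in direction $g$, $L_n$ is the average log-likelihood ratio, and $K_n\ge0$ is the Kullback–Leibler loss.

If $u$ is a finite convex function, then $\hat\phi-tu$ is concave for $t\ge0$. Also $(1+t)\hat\phi$ is concave for $t>-1$. Differentiating the criterion at $t=0$ gives the known relations
$$
T_n(u)\ge0\quad\text{for convex }u,\qquad T_n(\hat\phi)=0. \tag{1}
$$
The second relation implies
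$$
T_n(-\phi_0)+K_n=L_n. \tag{2}
$$
By (1), $T_n$ vanishes on affine functions. Hence, if $S_n$ and $\hat\Sigma$ are the covariance matrices of $\mathbb P_n$ and $\hat P$, then
$$
\hat A:=S_n-\hat\Sigma=T_n(xx^{\mathrm T}).
$$
Apart from the choice of divisor in $S_n$, this is the smoothing matrix of Chen and Samworth (2013).

### 3.2. Assumptions and asymptotic results

We work under the following conditions.

**(C1)** The function $\phi_0$ is finite and twice continuously differentiable on $\mathbb R^d$.

**(C2)** The matrix $H(x)=-\nabla^2\phi_0(x)$ satisfies $aI\preceq H(x)\preceq bI$ for all $x$, where $0<a\le b<\infty$.

**Remark 1.** These conditions hold for nondegenerate normal and skew-normal densities, and for mixtures of $N(\mu,I)$ and $N(-\mu,I)$ with $|\mu|<1$. By (C2), $f_0e^{tg}$ is log-concave for every smooth compactly supported $g$ and all small $|t|$. The tangent space of the model is therefore the whole of $L_2^0(P)$. Consequently $g-Pg$ is the efficient influence function for $Pg$, and $P\phi_0-\phi_0$ is that for the entropy.

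Let $\mathcal G$ be the class of $C^2$ functions with $-I\preceq\nabla^2g\preceq I$. For $g\in\mathcal G$, the functions $|x|^2/2\pm g$ and $-\phi_0-a|x|^2/2$ are convex. Thus (1) and (2) give the approximate score equation
$$
\sup_{g\in\mathcal G}|T_n(g)|=\tfrac12\operatorname{tr}\hat A\le a^{-1}T_n(-\phi_0)\le a^{-1}L_n. \tag{3}
$$
Define
$$
\alpha=\begin{cases}2/(d+4),&d\le3,\\ 1/d,&d\ge4,\end{cases}
\qquad
\gamma_n=\begin{cases}n^{-2\alpha},&d\ne4,\\ n^{-1/2}\log n,&d=4.\end{cases}
$$
Theorem 1 bounds the error in (3).

**Theorem 1.** *Under (C1) and (C2), each of $L_n$, $K_n$ and $\operatorname{tr}\hat A$ is $O_P(\gamma_n)$.*

For $d\le3$ and up to logarithms, this rate is contained in the work cited in Section 1. We need it without logarithms, and in all dimensions.

Write $s=v+\sigma$ with $v$ a nonnegative integer and $\sigma\in(0,1]$. Let $\mathcal H(s)$ be the class of functions on $\mathbb R^d$ whose derivatives up to order $v$ are bounded by one, and whose derivatives of order $v$ are $\sigma$-Hölder with constant one.

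**Theorem 2.** *Let $d\le3$ and assume (C1) and (C2).*

(i) *For every $s>d/2$,*
$$
\sup_{g\in\mathcal G\cup\mathcal H(s)}|\hat Pg-\mathbb P_ng|=o_P(n^{-1/2}).
$$
*In particular, $\sqrt n(\hat P-P)$ converges weakly in $\ell^\infty\{\mathcal H(s)\}$ to the $P$-Brownian bridge.*

(ii) *$\hat\Sigma=S_n+o_P(n^{-1/2})$ and $-\int\hat f\log\hat f=-\mathbb P_n\phi_0+o_P(n^{-1/2})$.*

*All these estimators are therefore asymptotically normal and efficient.*

The range $s>d/2$ cannot be enlarged. For $s\le d/2$, Sudakov's minoration shows that the Brownian bridge has no tight version on $\mathcal H(s)$.

## 4. Bias of the plug-in estimators

### 4.1. The limiting constant

For a parallelepiped $Q$ and a positive definite matrix $G$, let $\mathcal W(Q,G)$ be the set of continuous functions $w$ on $\mathbb R^d$ that vanish outside $Q$ and for which $x^{\mathrm T}Gx/2-w(x)$ is convex. Put $\mathcal W_R=\mathcal W([0,R]^d,I)$. Let $W$ be Gaussian white noise and $\Pi$ a Poisson process of unit intensity on $\mathbb R^d$. Define
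$$
F(R)=
\begin{cases}
E\sup_{v\in\mathcal W_R}\big\{\int v\,dW-\tfrac12\int v^2\big\},&d\le3,\\[3pt]
E\sup_{v\in\mathcal W_R}\big\{\int v\,d\Pi-\int v\big\},&d\ge5,
\end{cases}
\qquad
\theta_d=\sup_{R>0}\frac{F(R)}{R^d}.
$$
For a field $G(x)$ of positive definite matrices, let
$$
J(G)=\theta_d\int\{\det G(x)\}^{\alpha}f_0(x)^{1-2\alpha}\,dx.
$$

### 4.2. Sampling properties

The next theorem shows that the rate in Theorem 1 is exact when $d\ne4$, and identifies the limits.

**Theorem 3.** *Let $d\ne4$ and assume (C1) and (C2). Then $0<\theta_d<\infty$, and in probability,*
$$
n^{2\alpha}L_n\to J(H),\qquad n^{2\alpha}K_n\to(1-d\alpha)J(H).
$$
*Moreover, for every $C^2$ function $g$ with bounded Hessian,*
$$
n^{2\alpha}(\mathbb P_ng-\hat Pg)\to\alpha\theta_d\int\operatorname{tr}(H^{-1}\nabla^2g)\,(\det H)^\alpha f_0^{1-2\alpha}\,dx. \tag{4}
$$

For $d\le3$ it follows that $K_n/L_n\to(4-d)/(4+d)$, whatever the density. The exact limit of the loss appears to be new even for $d=1$. For $d\ge5$ we have $1-d\alpha=0$, so that $K_n=o_P(n^{-2/d})$.

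**Theorem 4.** *Let $d=4$ and assume (C1) and (C2). Then*
$$
\lim_{\epsilon\downarrow0}\limsup_{n\to\infty}\operatorname{pr}\big\{\operatorname{tr}\hat A\le\epsilon(\log n/n)^{1/2}\big\}=0.
$$

**Corollary 1.** *Under (C1) and (C2), the covariance matrix of $\hat f$ is root-$n$ consistent if and only if $d\le3$. The same is true of its entropy. For $d\ge5$, in probability,*
$$
n^{2/d}(\hat\Sigma-\Sigma)\to-\frac{2\theta_d}{d}\int H^{-1}(\det H)^{1/d}f_0^{1-2/d}\,dx,
\qquad
n^{2/d}\Big(-\int\hat f\log\hat f+P\phi_0\Big)\to-J(H).
$$

*Proof.* We have $\hat\Sigma=S_n-\hat A$ and, by (1), $-\int\hat f\log\hat f=-\mathbb P_n\phi_0-L_n$. Both $S_n$ and $\mathbb P_n\phi_0$ are root-$n$ consistent, and $L_n\ge a\operatorname{tr}\hat A/2$ by (3). Now apply Theorem 2 for $d\le3$, Theorem 4 for $d=4$, and Theorem 3 with quadratic $g$ for $d\ge5$. ∎

## 5. An example

Let $P$ be normal with covariance matrix $\Sigma$, and let $d\ne4$. Then $H=\Sigma^{-1}$, and integration gives
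$$
J(H)=J_d:=\theta_d(2\pi)^{d\alpha}(1-2\alpha)^{-d/2}.
$$
Theorem 3 yields
$$
\hat\Sigma=(1-2\alpha J_dn^{-2\alpha})S_n+o_P(n^{-2\alpha}).
$$
To first order, the MLE shrinks the sample covariance matrix by the same factor in every direction. The amount of shrinkage is of order $n^{-4/5}$, $n^{-2/3}$ and $n^{-4/7}$ for $d=1,2,3$, which is below the sampling error. It is of order $n^{-2/5}$ for $d=5$ and $n^{-1/5}$ for $d=10$. In those cases a Wald interval for a variance, centered at the fitted value, has coverage tending to zero.

## 6. Concluding remarks

We have shown that the log-concave MLE has the plug-in property in dimensions one to three and loses it from dimension four onward. For $d\ne4$, the bias of smooth linear functionals and the likelihood ratio are governed by the single functional $J$.

Some questions are not settled here. For $d=4$, our bounds on $\operatorname{tr}\hat A$ differ by a factor $(\log n)^{1/2}$, although they suffice to rule out root-$n$ consistency. The constants $\theta_d$ are characterized but not evaluated. Indicator functions, and densities whose log-curvature vanishes or is unbounded, lie outside our assumptions.

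## Appendix

Below, $c$ and $C$ are positive constants that depend only on $d$ and $f_0$, unless a subscript or a comment says otherwise. Lebesgue measure is written $|\cdot|$, and $2B$ is the open ball concentric with $B$ of twice the radius. Inequalities between Hessians are meant in the sense of distributions. Put
$$
\hat w=\hat\phi-\phi_0,\qquad \rho(t)=e^t-1-t,\qquad
\mathcal L_n(w)=\mathbb P_nw-P(e^w-1).
$$
Then $L_n=\mathcal L_n(\hat w)$, and $\nabla^2\hat w\preceq H$ inside the convex hull of the data. For bounded $w$ we have $\mathcal L_n(w)=(\mathbb P_n-P)w-P\rho(w)$.

We have $\rho(t)\ge\rho(-|t|)\ge\min(|t|,t^2)/3$, and $\rho(-|t|)$ is a convex function of $|t|$. By Jensen's inequality, on any set of finite positive volume,
$$
\text{the average of }\rho(w)\text{ is at least }\min(m,m^2)/3,\text{ where }m\text{ is the average of }|w|. \tag{5}
$$

### A.1. Technical lemmas

For a ball $B$ of radius $r$, let $\mathcal V(B)$ be the class of concave functions on $B$ that are bounded in absolute value by one and have Lipschitz constant at most $1/r$.

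**Lemma 1.** *Let $w$ be finite and continuous on $2B$, with $\nabla^2w\preceq3bI$, and let $m$ be the average of $|w|$ over $2B$. Then on $B$ the function $w$ is the difference of two members of $C(m+r^2)\mathcal V(B)$. In particular,*
$$
\sup_B|w|+r\operatorname{Lip}_B(w)\le C(m+r^2).
$$

*Proof.* A concave function $v$ on $2B$ satisfies $\sup_B|v|+r\operatorname{Lip}_B(v)\le C|2B|^{-1}\int_{2B}|v|$ [Evans and Gariepy (1992), Section 6.3]. With $z$ the center of $B$, apply this to $w-3b|x-z|^2/2$ and to $-3b|x-z|^2/2$. ∎

Let $\tau(N)$ equal $N^{-1/2}$, $N^{-1/2}\log N$ or $N^{-2/d}$ according as $d\le3$, $d=4$ or $d\ge5$.

**Lemma 2.** *Let $\xi$ be either the restriction of $\sum_{i\le n}\delta_{X_i}$ to a fixed measurable subset of $B$, or a Poisson process on $B$. Suppose that its expected number of points is at most $N$, where $N\ge2$. Then for every $q\ge1$,*
$$
\Big\|\sup_{v\in\mathcal V(B)}|\xi v-E\xi v|\Big\|_{L_q}\le C_qN\tau(N).
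$$

*Proof.* The supremum-norm $\epsilon$-entropy of $\mathcal V(B)$ is at most $C\epsilon^{-d/2}$ [Bronshtein (1976)]. In the first case, symmetrize and condition on the $m$ points of $\xi$. Chaining bounds the expected Rademacher supremum by
$$
C\inf_{0<\delta\le1}\Big\{m\delta+m^{1/2}\Big(1+\int_\delta^1\epsilon^{-d/4}d\epsilon\Big)\Big\}\le C(m+2)\tau(m+2).
$$
By the bounded differences inequality, its conditional $L_q$ norm exceeds this by at most $C_qm^{1/2}$. Finally, $(m+2)\tau(m+2)\le CN\tau(N)(1+m/N)$ and $\|m\|_{L_q}\le C_qN$. The Poisson case follows by binomial approximation and Fatou's lemma. ∎

**Lemma 3.** *If $u$ is a finite convex function, $w$ is bounded and $u-w$ is convex, then $T_n(u)+K_n\ge\mathcal L_n(w)$.*

*Proof.* By (1), $T_n(u)\ge\mathbb P_nw-\hat Pw$. The variational inequality for relative entropy gives
$$
\hat Pw\le K_n+\log Pe^w\le K_n+P(e^w-1).\qquad∎
$$

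We next record two properties of the classes $\mathcal W(Q,G)$.

First, the Hessian of $w\in\mathcal W(Q,G)$ is a matrix-valued measure carried by $Q$ and bounded above by $G\,dx$. Hence, if the sets $Q$ have disjoint interiors and $w_Q\in\mathcal W(Q,G_Q)$, then
$$
\nabla^2\sum_Qw_Q\preceq\sum_QG_Q1_Q,\qquad \mathcal L_n\Big(\sum_Qw_Q\Big)=\sum_Q\mathcal L_n(w_Q). \tag{6}
$$
It follows that $F$ is nondecreasing and $F(kR)\ge k^dF(R)$ for positive integers $k$. Therefore
$$
F(R)/R^d\to\theta_d\quad\text{as }R\to\infty. \tag{7}
$$
Considering the small multiples of one smooth bump function shows that $\theta_d>0$.

Second, suppose $Q$ has diameter of order $r$ and $z\in Q$. The concave function $w(x)-(x-z)^{\mathrm T}G(x-z)/2$ is quadratic outside $Q$. It is bounded below on $Q$ by its boundary values, and above by its tangent plane at a nearby exterior point. Thus $|w|\le C_Gr^2$. As in Lemma 1, $w$ is then the difference of two members of $C_Gr^2\mathcal V(B)$, for a ball $B\supset Q$ of radius of order $r$. For $d\ge5$, Lemma 2 now gives $F(R)\le CR^d$ for $R\ge2$, so $\theta_d<\infty$. Finiteness for $d\le3$ is proved in Section A.4.

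Fix a cube $D$, a positive definite matrix $G$ and $\kappa\ge1$, and put $r=\kappa\gamma_n^{1/4}$. The *tiles* of $(D,G)$ are the sets
$$
Q=z+rG^{-1/2}[0,1]^d,\qquad z\in rG^{-1/2}\mathbb Z^d,
$$
that are contained in $D$. Define
$$
\Xi(Q)=\sup_{w\in\mathcal W(Q,G)}\mathcal L_n(w)\ge0.
$$

**Lemma 4.** *Let $d\ne4$. Then $\gamma_n^{-1}\sum_Q\Xi(Q)$ converges in probability to a number $s(\kappa)$ satisfying*
$$
s(\kappa)\le\theta_d(\det G)^\alpha\int_Df_0^{1-2\alpha},
$$
*and $s(\kappa)$ tends to the right-hand side as $\kappa\to\infty$.*

*Proof.* In this proof, constants may depend on $D$, $G$ and $\kappa$. Changing one observation changes $\sum_Q\Xi(Q)$ by at most $Cr^2/n$. By the Efron–Stein inequality, the variance of the sum is at most $Cr^4/n=o(\gamma_n^2)$. It remains to find its mean.

Fix a tile and let $f_*=\min_Qf_0$. We make three replacements, each of which changes $E\,\Xi(Q)$ by $o(|Q|\gamma_n)$, uniformly over the tiles.

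1. Replace $P\rho(w)$ by $\frac12f_*\int w^2$. The error is $o(|Q|r^4)$, since $|w|\le Cr^2\to0$.

2. Replace $n\mathbb P_n$ by a Poisson process of intensity $nf_0$. This adds or removes, on average, at most $Cn^{1/2}|Q|$ points in $Q$. The error is at most $Cr^2n^{-1/2}|Q|$.

3. Split this process on $Q$ into independent processes of intensities $nf_*$ and $n(f_0-f_*)$, and discard the centered contribution of the second. With $N=n|Q|$, the second has $o(N)$ expected points. Here $N\to\infty$ and $\tau(N)=O(\gamma_n^{1/2})$. By Lemma 2, the error is $o\{r^2N\tau(N)/n\}=o(|Q|\gamma_n)$.

Now substitute $x=z+\lambda G^{-1/2}y$ and $w(x)=\lambda^2v(y)$, for some $\lambda>0$. Put
$$
R=r/\lambda,\qquad \mu=nf_*\lambda^d(\det G)^{-1/2},
$$
and let $\Pi_\mu$ be a Poisson process of intensity $\mu$. We obtain
$$
nE\,\Xi(Q)=E\sup_{v\in\mathcal W_R}\Big\{\lambda^2\Big(\int v\,d\Pi_\mu-\mu\int v\Big)-\frac{\mu\lambda^4}{2}\int v^2\Big\}+o(n|Q|\gamma_n). \tag{8}
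$$

*Case $d\le3$.* Choose $\lambda$ so that $\mu\lambda^4=1$. Then $\mu\to\infty$, and
$$
R=\kappa\{f_*(\det G)^{-1/2}\}^{1/(d+4)}
$$
stays in a compact subset of $(0,\infty)$. The class $\mathcal W_R$ has a finite supremum-norm entropy integral. Hence $\mu^{-1/2}(\Pi_\mu-\mu\,dy)$ converges weakly to $W$ on this class [van der Vaart and Wellner (1996), Section 3.5]. Lemma 2 gives uniform integrability, so the expectation in (8) is $F(R)+o(1)$. The convergence is uniform in $R$, because after rescaling to the unit cube both expectations are uniformly Lipschitz in $R$.

Since $R^d=n|Q|\gamma_n(\det G)^\alpha f_*^{1-2\alpha}$, summing over the tiles gives
$$
s(\kappa)=(\det G)^\alpha\int_D\frac{F(R_x)}{R_x^d}\,f_0(x)^{1-2\alpha}\,dx,
\qquad R_x=\kappa\{f_0(x)(\det G)^{-1/2}\}^{1/(d+4)}.
$$
The assertions follow from (7) and Fatou's lemma.

*Case $d\ge5$.* Choose $\lambda$ so that $\mu=1$. Then $\lambda\to0$ and $R\to\infty$. The expectation in (8) is at most $\lambda^2F(R)\le\theta_d\lambda^2R^d$. Restricting $v$ to sums over subcubes of a fixed side $R_0$ shows that it is at least
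$$
\lambda^2\lfloor R/R_0\rfloor^d\{F(R_0)-C\lambda^2R_0^{d+4}\}.
$$
As $R_0$ is arbitrary, it equals $\{\theta_d+o(1)\}\lambda^2R^d$. Finally, $\lambda^2R^d=n|Q|\gamma_n(\det G)^\alpha f_*^{1-2\alpha}$. Summing over the tiles proves the lemma, with equality for every $\kappa$. ∎

### A.2. Proof of Theorem 1

By (2) and (3), it is enough to bound $L_n$. We take $n$ large throughout.

*Step 1: preliminary bounds.* Let $c_0=\alpha/50$, and fix an integer $j_0$ with $c_0(j_0-1)>2$. For $-1\le j\le j_0+1$, define
$$
\Omega_j=\{f_0\ge4^{-j}n^{-9/10}\}\subset\Omega^*=\{f_0\ge n^{-19/20}\}.
$$
By (C2), $|x|+|\nabla\phi_0(x)|\le C(\log n)^{1/2}$ on $\Omega^*$. Thus $f_0$ varies by a factor $1+o(1)$ over distances $O(1/\log n)$ from any point of $\Omega^*$.

Partition $\mathbb R^d$ into cubes of side $1/\log n$. With probability tending to one, every cube that meets $\Omega_{j_0+1}$ contains an observation. Each point of $\Omega_{j_0}$ then has an observation in each of its $2^d$ orthants, so $\Omega_{j_0}$ lies in the convex hull of the data. We work on this event and put
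$$
M_j=\int_{\Omega_j}\rho(\hat w)\,dP,\qquad 0\le j\le j_0.
$$

Since $f_0$ is continuous, $\hat f$ converges to it uniformly almost surely [Cule and Samworth (2010), Theorem 4]. Hence $\sup\hat\phi=O_P(1)$. Together with $\mathbb P_n\hat\phi\ge\mathbb P_n\phi_0$, this shows that $\min_i\hat\phi(X_i)\ge-O_P(n)$. By concavity the same bound holds throughout the convex hull. Thus $M_{j_0}=O_P(n)$.

Condition (C2) also gives
$$
\int_{\Omega_{-1}^c}(1+|\phi_0|)\,dP\le Cn^{-0.85}=o(\gamma_n).
$$
The contribution of $\Omega_j^c$ to $\mathcal L_n(\hat w)$ is at most
$$
t_n=\mathbb P_n\{1_{\Omega_0^c}(|\sup\hat\phi|+|\phi_0|)\}+P(\Omega_0^c)=o_P(\gamma_n).
$$
Consequently, for $0\le j\le j_0$,
$$
L_n\le t_n+(\mathbb P_n-P)(\hat w1_{\Omega_j})-M_j. \tag{9}
$$

*Step 2: local bounds.* Let $\ell(x)=\gamma_n^{1/4}f_0(x)^{-\alpha/2}$, which is at most $n^{-c_0}$ on $\Omega^*$. Choose a maximal family of points $x_k\in\Omega^*$ such that the balls with centers $x_k$ and radii $\ell_k/4$ are disjoint, where $\ell_k=\ell(x_k)$. Since $\ell$ varies slowly, the balls $B_k$ with centers $x_k$ and radii $\ell_k$ cover $\Omega^*$, and the balls $2B_k$ have bounded overlap. Put $U_k=B_k\setminus\bigcup_{i<k}B_i$ and
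$$
\zeta_k=\frac1{P(B_k)}\max_{0\le j\le j_0}\ \sup_{v\in\mathcal V(B_k)}\big|(\mathbb P_n-P)(v1_{U_k\cap\Omega_j})\big|.
$$

The choice of $\ell$ ensures that $nP(B_k)\ge n^c$ and $\tau\{nP(B_k)\}\le C\ell_k^2$ in each of the cases $d\le3$, $d=4$ and $d\ge5$. Lemma 2 gives $\|\zeta_k\|_{L_q}\le C_q\ell_k^2$. There are at most $Cn$ balls. Taking $q$ large, we may therefore also assume that $\max_k\zeta_k\le n^{-c_0}$.

Let $\nu$ be the finite measure with density $f_0^{1-2\alpha}$. Define
$$
\mu_k=P(B_k)\ell_k^4/\gamma_n,\qquad Y_n=\sum_k\mu_k(1+\zeta_k^2/\ell_k^4)^2.
$$
Then $\mu_k\le C\nu(B_k)$, and hence $EY_n\le C$.

When $2B_k\subset\Omega_{j_0}$, let $m_k$ be the average of $|\hat w|$ over $2B_k$. By Lemma 1, every continuous $w$ with $\nabla^2w\preceq3bI$ and $|w|\le|\hat w|$ on $2B_k$ satisfies
$$
\big|(\mathbb P_n-P)(w1_{U_k\cap\Omega_j})\big|\le Ce_k,\qquad e_k=P(B_k)(m_k+\ell_k^2)\zeta_k. \tag{10}
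$$

If $0\le\zeta\le\epsilon\le1$, then $m\zeta\le\epsilon\min(m,m^2)+\zeta^2/\epsilon$ for all $m\ge0$. Combine this with (5), the bounded overlap and the Cauchy–Schwarz inequality. For fixed $\epsilon\in(0,1]$, and every possibly random set $\mathcal I$ of indices with $2B_k\subset\Omega_j$, we obtain
$$
\sum_{k\in\mathcal I}e_k\le C\epsilon M_j+\frac{C\gamma_n}{\epsilon}\Big\{Y_n\,\nu\Big(\bigcup_{k\in\mathcal I}B_k\Big)\Big\}^{1/2}. \tag{11}
$$

*Step 3: iteration.* Let $0\le j<j_0$, and bound the empirical term in (9) by (10), summing over the balls that meet $\Omega_j$. By (11) with a small fixed $\epsilon$, the balls with $2B_k\subset\Omega_j$ contribute at most $M_j/2+O_P(\gamma_n)$.

The other balls satisfy $2B_k\subset\Omega_{j+1}\setminus\Omega_{j-1}$. For them we use $m_k+\ell_k^2\le2+\min(m_k,m_k^2)$, inequality (5) and $\zeta_k\le n^{-c_0}$. Their contribution is at most $Cn^{-c_0}(n^{-0.85}+M_{j+1})$. Therefore
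$$
L_n+M_j/2\le O_P(\gamma_n)+Cn^{-c_0}M_{j+1}.
$$
Since $L_n\ge0$ and $M_{j_0}=O_P(n)$, iterating from $j=j_0-1$ down to $j=1$ gives
$$
M_1=O_P(\gamma_n). \tag{12}
$$
The case $j=0$ then gives $L_n=O_P(\gamma_n)$. ∎

### A.3. Proof of Theorem 2

For $d\le3$ we have $\gamma_n=o(n^{-1/2})$. The assertion for $\mathcal G$ follows from (3) and Theorem 1. Part (ii) follows from Theorem 1 and the identities $\hat\Sigma=S_n-\hat A$ and $\int\hat f\log\hat f=\mathbb P_n\phi_0+L_n$.

For $\mathcal H(s)$ we may assume that $d/2<s\le2$. Let $g_\delta$ be the convolution of $g\in\mathcal H(s)$ with a smooth, symmetric, compactly supported probability kernel of bandwidth $\delta=\gamma_n^{1/4}$. Then
$$
\|g-g_\delta\|_\infty\le C_s\delta^s,\qquad\|\nabla^2g_\delta\|_\infty\le C_s\delta^{s-2},\qquad g_\delta\in\mathcal H(s).
$$
Decompose the score as
$$
T_n(g)=T_n(g_\delta)-(\hat P-P)(g-g_\delta)+(\mathbb P_n-P)(g-g_\delta)=\mathrm I+\mathrm{II}+\mathrm{III}.
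$$

By (3), $\mathrm I=O_P(\delta^{s-2}\gamma_n)$. Pinsker's inequality gives $\|\hat f-f_0\|_1\le(2K_n)^{1/2}$, so $\mathrm{II}=O_P(\delta^s\gamma_n^{1/2})$. Both bounds are uniform in $g$ and equal $O_P\{n^{-(s+2)/(d+4)}\}$. This is $o_P(n^{-1/2})$ because $s>d/2$.

The class $\mathcal H(s)$ is $P$-Donsker when $s>d/2$ and the square roots of the probabilities of the unit lattice cubes are summable [van der Vaart and Wellner (1996), Example 2.10.25]. The latter holds by (C2). Asymptotic equicontinuity now gives $\mathrm{III}=o_P(n^{-1/2})$ uniformly in $g$, and the weak convergence follows. ∎

### A.4. Proof of Theorem 3

*Step 1: lower bound.* Let $u$ be a $C^2$ function with a bounded, positive definite Hessian. Fix a cube $D$ and $\eta>0$. Partition $D$ into finitely many cubes $D_i$ on which
$$
G_i\preceq\nabla^2u\preceq(1+\eta)G_i
$$
for constant matrices $G_i$. For each tile $Q$ of $(D_i,G_i)$, take any $w_Q\in\mathcal W(Q,G_i)$. By (6), $u-\sum_Qw_Q$ is convex. Lemma 3 therefore gives
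$$
T_n(u)+K_n\ge\sum_Q\Xi(Q).
$$

Apply Lemma 4 to each $D_i$, and let $\kappa\to\infty$, $\eta\to0$ and $D\uparrow\mathbb R^d$. For every $y<J(\nabla^2u)$, we find that
$$
\operatorname{pr}\{T_n(u)+K_n\ge y\gamma_n\}\to1. \tag{13}
$$
For $u=-\phi_0$, the sum in (13) is $L_n$. Theorem 1 then shows that $\theta_d<\infty$, and we obtain $L_n/\gamma_n\ge J(H)-o_P(1)$.

*Step 2: cutting $\hat w$ into tiles.* Fix $\eta\in(0,1/4)$ and a cube $D$ with $\nu(D^c)\le\eta$. Partition $D$ into cubes $D_i$, with centers $y_i$, on which
$$
(1-\eta)H(y_i)\preceq H\preceq(1+\eta)H(y_i).
$$
Use the tiles of $(D_i,G_i)$ with $G_i=(1+2\eta)H(y_i)$. For large $n$, the unit neighborhood of $D$ lies in $\Omega_0$.

Take a smooth function with values in $[0,1]$ that has compact support in $(0,1)^d$ and equals one on $[\eta,1-\eta]^d$. Let $\chi_Q$ be its affine image on the tile $Q$. Then $|\nabla\chi_Q|\le C_\eta/r$ and $|\nabla^2\chi_Q|\le C_\eta/r^2$.

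For $\beta\in(0,1)$, call $Q$ *good* if $|\hat w|\le\beta r^2$ on the $r$-neighborhood of $Q$, and *bad* otherwise. On a good tile, Lemma 1 applied to balls of radius $\beta^{1/2}r/2$ gives $|\nabla\hat w|\le C\beta^{1/2}r$ almost everywhere. The product rule yields
$$
\nabla^2(\chi_Q\hat w)\preceq H+C_\eta\beta^{1/2}I\quad\text{on }Q.
$$
Choose $\beta$ so that $C_\eta\beta^{1/2}\le\eta a$. Then $\chi_Q\hat w\in\mathcal W(Q,G_i)$ for every good tile $Q\subset D_i$.

If $Q$ is bad, there is a point within distance $r$ of it at which $|\hat w|>\beta r^2$. Apply Lemma 1 to a ball $B$ about this point of radius $c\beta^{1/2}r$, with $c$ small. The average of $|\hat w|$ over $2B$ is then at least $c\beta r^2$, and (5) gives
$$
\int_{2B}\rho(\hat w)\,dP\ge c_\eta r^{d+4}.
$$
These balls have bounded overlap. Hence the total volume of the bad tiles is at most
$$
C_\eta r^{-4}M_1=C_\eta\kappa^{-4}M_1/\gamma_n. \tag{14}
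$$

*Step 3: upper bound.* Put $\chi=\sum_{Q\ \mathrm{good}}\chi_Q$ and $w^*=\chi\hat w$. Then $\nabla^2w^*\preceq3bI$ and $|w^*|\le|\hat w|$. Also $\rho(w^*)\le\rho(\hat w)$, because $\rho$ is convex with its minimum at zero. By (9) and (6),
$$
L_n\le t_n+\sum_Q\Xi(Q)+(\mathbb P_n-P)\{(\hat w-w^*)1_{\Omega_0}\}. \tag{15}
$$
Let $\mathcal I$ index the balls $B_k$ that meet $\Omega_0$ and are not contained in $\{\chi=1\}$. Applying (10) to both $\hat w$ and $w^*$ bounds the last term in (15) by $C\sum_{k\in\mathcal I}e_k$.

A ball that meets $D$ has radius at most $C_\eta\gamma_n^{1/4}$, which is at most $\eta r$ once $\kappa$ is large. Thus $\bigcup_{k\in\mathcal I}B_k$ is contained in the union of four sets:

- the complement of $D$, of $\nu$-measure at most $\eta$;
- the untiled part of $D$, of $\nu$-measure $o(1)$;
- boundary layers occupying a fraction at most $C\eta$ of each tile;
- the bad tiles.

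By (12) and (14), we can fix $\kappa$ so large that this union has $\nu$-measure at most $C\eta$, with probability at least $1-\eta$ for all large $n$. On that event, (11) with $j=1$ and $\epsilon=\eta^{1/4}$ gives
$$
\gamma_n^{-1}\sum_{k\in\mathcal I}e_k\le C\eta^{1/4}(M_1/\gamma_n+Y_n^{1/2}).
$$
The sequence in parentheses is tight and does not depend on $\eta$ or $\kappa$.

Since $G_i\preceq(1+2\eta)(1-\eta)^{-1}H$ on $D_i$, Lemma 4 gives
$$
\gamma_n^{-1}\sum_Q\Xi(Q)\le\Big(\frac{1+2\eta}{1-\eta}\Big)^{d\alpha}J(H)+o_P(1).
$$
Substitute these bounds in (15) and let $\eta\to0$. Together with Step 1, this proves that $L_n/\gamma_n\to J(H)$ in probability.

*Step 4: differentiation.* Let $g$ be $C^2$ with bounded Hessian. For small $|t|$, the function $u=-\phi_0+tg$ is of the kind considered in Step 1. By (2), $T_n(u)+K_n=L_n+tT_n(g)$. Therefore (13) and Step 3 give
$$
t\,T_n(g)/\gamma_n\ge J(H+t\nabla^2g)-J(H)-o_P(1).
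$$
Use this for both signs of $t$, and then let $t\to0$. It follows that $T_n(g)/\gamma_n$ converges in probability to the derivative of $J(H+t\nabla^2g)$ at $t=0$. By (C2) and dominated convergence, this derivative exists and equals the right-hand side of (4).

Taking $g=-\phi_0$ gives $T_n(-\phi_0)/\gamma_n\to d\alpha J(H)$. The limit of $K_n/\gamma_n$ now follows from (2). ∎

### A.5. Proof of Theorem 4

By (3), the linear map $\nabla^2g\mapsto T_n(g)$, defined for $g\in C_c^\infty(\mathbb R^4)$, is bounded in the supremum norm by $\operatorname{tr}\hat A/2$. The Hahn–Banach and Riesz theorems provide finite signed measures $\Lambda_{ij}$, each of total variation at most $C\operatorname{tr}\hat A$, such that
$$
T_n(g)=\sum_{i,j}\int\partial_{ij}g\,d\Lambda_{ij},\qquad g\in C_c^\infty(\mathbb R^4).
$$

Let $\omega$ be a smooth, radial, nonincreasing function that equals one for $|x|\le1$ and zero for $|x|\ge2$. Define
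$$
k(x)=|x|^{-2}\{\omega(n^{1/6}x)-\omega(n^{1/5}x)\},\qquad
u_n(x)=T_n\{k(x-\cdot)\}=\sum_{i,j}(\partial_{ij}k*\Lambda_{ij})(x).
$$
The function $k$ is smooth with compact support, and $|\nabla\partial_{ij}k(x)|\le C|x|^{-5}$. Since $|x|^{-2}$ is harmonic away from the origin in $\mathbb R^4$, $\Delta k$ is supported on two annuli and $\|\Delta k\|_1\le C$. Hence the Fourier transform of $\partial_{ij}k$ is bounded by $C$.

By the Calderón–Zygmund theorem [Stein (1970), Chapter II, Section 2], convolution with a kernel having these two properties is of weak type $(1,1)$, with a constant that does not depend on $n$. The bound extends to finite measures by mollification. Thus, for all $t>0$,
$$
|\{x:|u_n(x)|>t\}|\le C\operatorname{tr}\hat A/t. \tag{16}
$$

Write $u_n=v_n-k*(\hat f-f_0)$, where $v_n(x)=(\mathbb P_n-P)k(x-\cdot)$, and put $s_n=(\log n/n)^{1/2}$. We have
$$
\|k\|_1\le Cn^{-1/3},\qquad\|k\|_\infty\le Cn^{2/5},\qquad c\log n\le\int k^2\le C\log n.
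$$
By Theorem 1 and Pinsker's inequality,
$$
\|k*(\hat f-f_0)\|_1=O_P\{n^{-7/12}(\log n)^{1/2}\}=o_P(s_n). \tag{17}
$$

Uniformly over $x\in[0,1]^4$, the variance of $v_n(x)$ lies between $cs_n^2$ and $Cs_n^2$. The Berry–Esseen theorem and the bound on $\|k\|_\infty$ give
$$
\operatorname{pr}\{|v_n(x)|\le2\epsilon s_n\}\le C\epsilon+o(1).
$$
By Fubini's theorem and Markov's inequality, with probability at least $1-C\epsilon-o(1)$ we have $|v_n|>2\epsilon s_n$ on a subset of $[0,1]^4$ of volume at least $3/4$. In view of (17), with probability at least $1-C\epsilon-o(1)$ we have $|u_n|>\epsilon s_n$ on a set of volume at least $1/2$. On this event, (16) gives $\operatorname{tr}\hat A\ge c\epsilon s_n$. Since $\epsilon$ is arbitrary, the theorem follows. ∎
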